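\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb,hyperref}
\newtheorem{theorem}{\sc{Theorem:}}[section]
\newtheorem{definition}[theorem]{\sc{Definition:}}
\newtheorem{lemma}[theorem]{\sc{Lemma:}}
\newtheorem{proposition}[theorem]{\sc{Proposition:}}
\newtheorem{corollary}[theorem]{\sc{Corollary:}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc{Remark:}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[TWISTOR SPACES OF ANOSOV SURFACES]{HOLOMORPHIC CONVEXITY OF THE TWISTOR SPACE OF AN ANOSOV SURFACE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that the interior of the transport twistor space of a closed Anosov surface is holomorphically convex, which answers a question of Bohr, Lefeuvre and Paternain. The same holds for Anosov magnetic flows, and it fails as soon as there is a pair of conjugate points. We deduce that the twistor space of every simple surface has Stein interior. In the last section we show that for Anosov surfaces the interior, as an abstract complex manifold, determines the metric up to scale.
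\end{abstract}
\maketitle

\section{Introduction}

Let \((M,g)\) be a smooth, connected, oriented Riemannian surface with Gaussian curvature \(K\). On the unit tangent bundle \(SM\) we have the geodesic vector field \(X\), the generator \(V\) of rotations in the fibres, and \(X_\bot:=[X,V]\). They satisfy
\[[V,X_\bot]=X,\qquad [X,X_\bot]=-KV.\]
We write \(\alpha,\beta,\nu\) for the coframe dual to \(X,X_\bot,V\), and \(d\Sigma^3\) for the associated volume. A real function \(\lambda\in C^\infty(M)\) determines a \textit{magnetic flow} \(\varphi_t\), with generator and magnetic curvature
\[F:=X+\lambda V,\qquad \K:=K+X_\bot\lambda+\lambda^2.\]
An orbit has \textit{conjugate points} if some non-trivial solution of \(\ddot y+\K y=0\) along it vanishes twice. The geodesic flow is the case \(\lambda=0\), and when \(M\) is closed and that flow is Anosov we call \((M,g)\) an Anosov surface. A closed oriented surface with an Anosov magnetic flow has genus at least two \cite{PT}.

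Put \(\Omega_k:=\{w\in C^\infty(SM):Vw=ikw\}\). Then \(X=\eta_++\eta_-\), where \(\eta_\pm:=\frac12(X\pm iX_\bot)\) maps \(\Omega_k\) to \(\Omega_{k\pm1}\) \cite{GK}. For \(m\geq0\) the kernel \(\mathcal H_m\) of \(\eta_-\) on \(\Omega_m\) is the space of holomorphic \(m\)-differentials. A distribution \(w=\sum_{k\geq0}w_k\) without negative Fourier components is called \textit{fibrewise holomorphic}. It is invariant under the flow exactly when
\begin{equation}\label{eq:rec}
\eta_+w_{k-1}+ik\lambda w_k+\eta_-w_{k+1}=0\quad\mbox{for all }k.
\end{equation}

These distributions are the main tool in tensor tomography on Anosov surfaces. Paternain, Salo and Uhlmann \cite{PSU14}, and Ainsworth \cite{A} in the magnetic case, combine the Pestov identity with the two solutions of the Riccati equation to extend each holomorphic \(1\)-form to a solution of (\ref{eq:rec}). They then multiply the extensions and use Max Noether's theorem to reach the quadratic differentials. For geodesic flows the method was carried to all degrees in \cite{G}, and such distributions also underlie the marked length spectrum rigidity theorem of \cite{GLP}.

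Bohr and Paternain \cite{BP} observed that (\ref{eq:rec}) is a Cauchy--Riemann equation. Let
\[Z:=\{(x,v)\in TM:|v|_g<1\},\]
with projection \(\pi\) and fibres \(Z_x\), and regard \(M\subset Z\) as the zero section. We identify \(Z\setminus M\) with \(SM\times(0,\infty)\) through \((v,s)\mapsto e^{-s}v\), and declare \(T^{0,1}Z\) to be spanned there by
\begin{equation}\label{eq:AB}
\begin{split}
A&:=V+i\partial_s,\\
B&:=e^{-s}\eta_++e^s\eta_-+\lambda V=\cosh s\,X-i\sinh s\,X_\bot+\lambda V.
\end{split}
\end{equation}
This extends to a complex structure on \(Z\) (see Section~\ref{sec:levi}). For \(\lambda=0\) the result is the interior of the \textit{transport twistor space}, denoted \(Z^\circ\) in \cite{BLP}; we shall simply call \(Z\) the twistor space. Expanding a holomorphic function \(f\in\cO(Z)\) along the fibres gives
\[f=\sum_{k\geq0}e^{-ks}w_k,\qquad w_k\in\Omega_k,\]
and \(Bf=0\) becomes (\ref{eq:rec}). For closed \(M\) we call \(f\) \textit{temperate} if \(\|w_k\|_{L^2}\) grows at most polynomially, in which case \(\sum w_k\) is an invariant distribution. When \(\lambda=0\), every fibrewise holomorphic invariant distribution arises in this way \cite[Theorem 1.1]{BLP}.

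The constructions above prescribe the first term of \(f\) at the zero section. They do not say whether holomorphic functions separate distant points, or whether they can be made large near a given point of the boundary. Recall that \(Z\) is \textit{holomorphically convex} if for each compact \(\cK\subset Z\) the hull
\[\{z\in Z:|f(z)|\leq\max\nolimits_\cK|f|\ \mbox{ for all }f\in\cO(Z)\}\]
is compact. Bohr, Lefeuvre and Paternain \cite{BLP} showed that this fails for spheres and holds for flat tori, and they asked whether it holds for Anosov surfaces. For \textit{simple} surfaces (non-trapping, with strictly convex boundary and no conjugate points), the question of whether \(Z\) is Stein was raised in \cite{BP}, where the flat case was settled. Global blow-down maps to \(\C^2\) have since been constructed for metrics near constant curvature \cite{BMP1} and for a family of non-simple surfaces \cite{MQ}.

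Our main result answers the question of \cite{BLP}. A complex manifold is \textit{strongly pseudoconvex} if it has a smooth exhaustion which is strictly plurisubharmonic outside a compact set.

\begin{theorem}\label{main} Suppose that \(M\) is closed and that the magnetic flow of \((M,g,\lambda)\) is Anosov.
\begin{enumerate}
\item \(Z\) is strongly pseudoconvex, and hence holomorphically convex. The zero section is its only irreducible compact curve, and collapsing it to a point \(y_0\) yields a normal Stein surface \(Y\).
\item The temperate functions are dense in \(\cO(Z)\).
\item If \(M\) is not hyperelliptic, then the extensions of a basis of \(\mathcal H_1\) generate the maximal ideal \(\mathfrak m\) of \(\cO_{Y,y_0}\), and \(\bigoplus_m\mathfrak m^m/\mathfrak m^{m+1}\) is the canonical ring \(\bigoplus_m\mathcal H_m\).
\end{enumerate}
\end{theorem}

In particular, invariant distributions separate any two points of \(Z\) which do not both lie on the zero section, and the hulls which they define are compact. Hyperbolicity can be traded for a sign condition on the curvature.

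\begin{theorem}\label{nonpos} The conclusion of Theorem~\ref{main}(1) also holds if \(M\) is closed of genus at least two, \(\lambda=0\) and \(K\leq0\).
\end{theorem}

\begin{theorem}\label{stein} Under the hypotheses of Theorem~\ref{main} or Theorem~\ref{nonpos}, \(\pi^{-1}(U)\) is Stein for every open set \(U\subsetneq M\).
\end{theorem}

By \cite{CEG}, a compact surface with strictly convex boundary, no conjugate points, and empty or hyperbolic trapped set embeds isometrically in a closed Anosov surface. We can therefore also answer the question of \cite{BP}.

\begin{corollary} The twistor space over the interior of such a surface, assumed oriented, is Stein. In particular this holds for every simple surface.
\end{corollary}

Some assumption on the flow is needed, as the next theorem shows.

\begin{theorem}\label{conj} Let \(M\) be an oriented surface without boundary, not necessarily compact. If some orbit of the magnetic flow has conjugate points, then \(Z\) has no smooth plurisubharmonic exhaustion and is not holomorphically convex.
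\end{theorem}

Tori without conjugate points are flat \cite{H}, and the Anosov metrics form the \(C^2\)-interior of the set of metrics without conjugate points \cite{R}. Together with the case of flat tori in \cite{BLP}, this gives the following.

\begin{corollary} Let \(\lambda=0\). A torus has holomorphically convex twistor space if and only if it is flat. A closed oriented surface is Anosov if and only if every metric in some \(C^2\)-neighbourhood of \(g\) has holomorphically convex twistor space.
\end{corollary}

\begin{remark} Among geodesic flows of closed oriented surfaces, one case is not decided here: higher genus metrics without conjugate points which are not Anosov and have positive curvature somewhere.
\end{remark}

Some of the proofs use two ingredients of \cite{A,PSU14}. We state them in the form in which they will be used. The first is due to Dairbekov and Paternain \cite{DP} (see also \cite[Section 2]{A}), and the second is \cite[Theorem 3.1]{A}.

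\begin{lemma}\label{riccati} For an Anosov magnetic flow on a closed surface there are continuous functions \(r^+>r^-\) on \(SM\), differentiable along the flow, which solve \(Fr+r^2+\K=0\).
\end{lemma}

\begin{theorem}\label{extension} For an Anosov magnetic flow on a closed surface, every \(a\in\mathcal H_1\) is the component \(w_1\) of an invariant distribution \(w=\sum_{k\geq1}w_k\) with \(\sum k^{-2}\|w_k\|^2_{L^2}<\infty\).
\end{theorem}

In \cite{A} the gap \(r^+-r^-\) is used in integrated form, to obtain the \(\alpha\)-controlled estimate. Here the same gap,  used pointwise, makes \(-\log s+\frac12\log(r^+-r^-)\) strictly plurisubharmonic near the boundary, once the second term has been smoothed. (A logarithmic weight also appears in the Carleman estimates of \cite{PS} in negative curvature.) Theorem~\ref{extension} is used near the zero section for Theorems~\ref{main}(2) and~\ref{stein}, and products of its solutions give Theorem~\ref{main}(3). Holomorphic convexity follows from the strict plurisubharmonicity near the boundary by Grauert's solution of the Levi problem \cite{Gr1,Gr3}.

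\begin{theorem}[\sc{Grauert}]\label{grauert} A strongly pseudoconvex surface \(Z\) is holomorphically convex and contains finitely many irreducible compact curves. There is a proper holomorphic map \(R\) onto a normal Stein surface \(Y\), with \(R_*\cO_Z=\cO_Y\), which collapses each connected component of the union of these curves and is biholomorphic elsewhere.
\end{theorem}

We close the paper with an application to rigidity. Let \(\lambda=0\). An orientation preserving homothety lifts, after rescaling the fibres, to a biholomorphism of twistor spaces. The antipodal map \(v\mapsto-v\) is also biholomorphic. Bohr, Monard and Paternain \cite{BMP2} proved that for Anosov surfaces these account for all biholomorphisms which are diffeomorphisms of the closed disc bundles. We remove the assumption at the boundary.

\begin{theorem}\label{rigid} Let \((M_1,g_1)\) and \((M_2,g_2)\) be closed, oriented Anosov surfaces. Every biholomorphism \(Z_1\to Z_2\) is, up to the antipodal map, the lift of an orientation preserving homothety. Moreover, if the \(\C\)-algebras \(\cO(Z_1)\) and \(\cO(Z_2)\) are isomorphic, then the surfaces are homothetic.
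\end{theorem}

\section{The Levi Form and Holomorphic Convexity}\label{sec:levi}

Take an isothermal coordinate with \(g=e^{2\sigma}|dz|^2\), and write tangent vectors as \(e^{-\sigma}\mu\), so that \(|\mu|=e^{-s}\). Then \(A=-2i\bar\mu\partial_{\bar\mu}\), and modulo \(\partial_{\bar\mu}\) the field \(\mu B\) equals
\[\Xi:=e^{-\sigma}\left(\mu^2\partial_z+\partial_{\bar z}+(\sigma_{\bar z}-\mu^2\sigma_z)\mu\partial_\mu\right)+i\lambda\mu^2\partial_\mu.\]
The fields \(\partial_{\bar\mu}\) and \(\Xi\) commute, and together with their conjugates they form a frame for \(|\mu|<1\). Thus \(Z\) is a complex surface, in which the fibres and the zero section are complex curves with their usual orientations. If \(w_k\in L^2\) solve (\ref{eq:rec}) and grow polynomially, then \(\sum e^{-ks}w_k\) converges in \(L^2_{\mathrm{loc}}(Z)\) and is annihilated by both fields, so it is holomorphic.

For a real function \(f\) and vector fields \(P,Q\) of type \((0,1)\), the Levi form is
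\[L_f(P,Q):=\partial\db f(\bar P,Q)=\bar PQf-[\bar P,Q]^{0,1}f.\]
From (\ref{eq:AB}) we find \([A,B]=[\bar A,A]=0\) and
\begin{align*}
[\bar A,B]&=-2(\cosh s\,X_\bot+i\sinh s\,X),\\
[\bar B,B]&=2i\sinh s\left((K\cosh s+X_\bot\lambda)V-\lambda X\right).
\end{align*}
Since
\[V^{0,1}=\frac A2,\qquad X^{0,1}=\frac{B-\lambda A}{2\cosh s},\qquad X_\bot^{0,1}=\frac{iB}{2\sinh s},\]
it follows that
\begin{equation}\label{eq:br}
\begin{split}
[\bar A,B]^{0,1}&=-i\coth s\,B-i\tanh s\,(B-\lambda A),\\
[\bar B,B]^{0,1}&=i\sinh s\left(K\cosh s+X_\bot\lambda+\frac{\lambda^2}{\cosh s}\right)A-i\lambda\tanh s\,B.
\end{split}
\end{equation}
For the rest of this section and the next, \(M\) is closed.

\begin{proposition}\label{levi} Given a real \(u\in C^\infty(SM)\), put
\[\psi_0:=-\log s-u,\qquad E:=-\left(F^2u+(Fu)^2+\K\right).\]
For \(Q=a\,sA+bB\) with \(a,b\in\C\) we have, uniformly as \(s\to0\),
\begin{align*}
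Q\psi_0&=-i(a-ibFu)+O(s)(|a|+|b|),\\
L_{\psi_0}(Q,Q)&=|Q\psi_0|^2+E|b|^2+O(s)(|a|^2+|b|^2).
\end{align*}
In particular, if \(E>0\) then \(\psi_0\) is strictly plurisubharmonic for small \(s\).
\end{proposition}
\begin{proof} We have \(A\psi_0=-i/s-Vu\). The function \(B\psi_0=-Bu\) is smooth up to \(s=0\), where it equals \(-Fu\). This gives the first formula. Using (\ref{eq:br}),
\begin{align*}
L_{\psi_0}(A,A)&=(V^2+\partial_s^2)\psi_0=s^{-2}+O(1),\\
L_{\psi_0}(A,B)&=i\coth s\,B\psi_0+O(1)=-is^{-1}Fu+O(1),\\
L_{\psi_0}(B,B)&=\bar BB\psi_0-is\K A\psi_0+O(s)=-F^2u-\K+O(s).
\end{align*}
Completing the square gives the second.
\end{proof}

\begin{lemma}\label{super} If the magnetic flow is Anosov, then \(u\) can be chosen with \(E>0\).
\end{lemma}
\begin{proof} Let \(u_0:=-\frac12\log(r^+-r^-)\). By Lemma~\ref{riccati}, \(Fu_0=\frac12(r^++r^-)\), the function \(F^2u_0\) is continuous, and
\[F^2u_0+(Fu_0)^2+\K=-\tfrac14(r^+-r^-)^2<0.\]
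It remains to smooth \(u_0\). For a mollifier \(\chi\in C_c^\infty(\R)\) let \(S_\chi h:=\int\chi(t)\,h\circ\varphi_t\,dt\). If \(\chi\) has small support, then \(F^jS_\chi u_0=S_\chi F^ju_0\) is uniformly close to \(F^ju_0\) for \(j\leq2\). Fix such a \(\chi\). The operators \(F^jS_\chi=(-1)^jS_{\chi^{(j)}}\) are bounded on \(C^0(SM)\). Hence \(u:=S_\chi h\) works for any smooth \(h\) which is uniformly close enough to \(u_0\).
\end{proof}

\begin{lemma}\label{curves} If \(M\) has genus at least two, then the zero section is the only irreducible compact curve in \(Z\).
\end{lemma}
\begin{proof} The group \(H_2(Z,\mathbb Z)\) is generated by \([M]\), and \(M\cdot M=\chi(M)<0\). Let \(\Gamma\neq M\) be an irreducible compact curve, with class \(d[M]\). It meets some fibre \(Z_x\), and it is not contained in that fibre, which is a disc. Positivity of intersections gives \(d=\Gamma\cdot Z_x>0\). But then \(\Gamma\cdot M=d\chi(M)<0\), which is impossible for distinct irreducible curves.
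\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)] Take \(u\) from Lemma~\ref{super}, and let \(t_0\) be so large that \(\psi_0\) is strictly plurisubharmonic on \(\{\psi_0\geq t_0\}\). Let \(\tau\) be a smooth convex function which is constant on \((-\infty,t_0]\) and satisfies \(\tau(t)=t\) for \(t\geq t_0+2\). Then \(\psi_1:=\tau\circ\psi_0\) extends by a constant across \(M\). It is a smooth plurisubharmonic exhaustion of \(Z\), and it is strictly plurisubharmonic where \(\psi_0\geq t_0+2\). Now apply Theorem~\ref{grauert} and Lemma~\ref{curves}.
\end{proof}

Later we shall need an exhaustion which is as strictly plurisubharmonic as the zero section allows.

\begin{definition} A smooth plurisubharmonic exhaustion \(\psi\) of \(Z\) is admissible if it is strictly plurisubharmonic on \(Z\setminus M\), and at each point of \(M\) the kernel of its Levi form is the tangent line to \(M\).
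\end{definition}

Let \(n\) be the genus of \(M\). In the Anosov case we fix a basis \(a^1,\dots,a^n\) of \(\mathcal H_1\), and denote by \(f^1,\dots,f^n\in\cO(Z)\) the extensions given by Theorem~\ref{extension}. They vanish on \(M\). The forms \(a^j\) have no common zero \cite{FK}, so at each point of \(M\) some \(df^j\) is non-zero.

\begin{proposition}\label{admissible} If the magnetic flow is Anosov, then there is an admissible \(\psi\) which equals \(\psi_0\) for small \(s\).
\end{proposition}
\begin{proof} Keep the notation of the last proof and let \(\cK:=\{\psi_1\leq t_0+3\}\). Since \(Y\) is Stein, each of its points has a neighbourhood which is embedded by finitely many global holomorphic functions. As \(R(\cK)\) is compact, we can enlarge the list \(f^1,\dots,f^n\) to a holomorphic map \(f:Z\to\C^N\) which is an immersion on \(\cK\setminus M\). Let \(\chi\) be a cutoff supported in \(\cK\) and equal to \(1\) near \(\{\psi_1\leq t_0+2\}\). Then \(\psi:=\psi_1+\varepsilon\chi|f|^2\) is admissible for small \(\varepsilon>0\). Indeed, \(\psi_1\) is strictly plurisubharmonic on the support of \(d\chi\), and along \(M\) the Levi form of \(\psi\) is \(\varepsilon|df|^2\).
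\end{proof}

In non-positive curvature there may be no gap to exploit. The missing positivity comes instead from an invariant distribution with prescribed zeroth component. Such distributions were constructed in \cite{PSU15}; we include the short duality argument, which is of the kind used in \cite{A,PSU14}.

\begin{proof}[Proof of Theorem~\ref{nonpos}] It suffices to construct an admissible exhaustion. Let \(K_0<0\) be the mean value of \(K\), and solve \(\Delta\phi=K-K_0\) on \(M\), where \(\Delta=\operatorname{div}\operatorname{grad}\).

Suppose that \(y\in C^\infty(SM)\) has only odd, positive Fourier components. The Pestov identity gives
\[\|VXy\|^2-\|Xy\|^2=\|XVy\|^2-(KVy,Vy)\geq0,\]
so \(\|(Xy)_0\|\leq\|VXy\|\). Thus \(VXy\mapsto-\langle Xy,\phi\rangle\) is a well defined bounded functional. It is represented by some \(h\in L^2(SM)\) having only even components of degree at least two. The distribution \(w:=\phi-Vh\) satisfies \(\langle Xy,w\rangle=0\) for all such \(y\). By parity this means \(Xw=\eta_-\phi\).

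Define \(f:=\phi+2\sum_{k\geq2}e^{-ks}w_k\in L^2_{\mathrm{loc}}(Z)\). Then
\[Af=0,\qquad Bf=e^s\eta_-\phi-e^{-s}\eta_+\phi.\]
In other words \(\db f=(\pi^*b)^{0,1}\), where \(b:=\db\phi-\partial\phi\) is an imaginary \(1\)-form on \(M\). The same computation with \(\partial_{\bar\mu}\) and \(\Xi\) shows that this holds across the zero section, so \(f\) is smooth. Differentiating \(\pi^*b=\db f-\partial\bar f\) yields \(\partial\db\re f=\pi^*\partial\db\phi\). From this and (\ref{eq:br}) we obtain, for \(Q=aA+cB\),
\begin{align*}
L_{\re f}(Q,Q)&=\Delta\phi\,\sinh s\cosh s\,|c|^2,\\
L_{-s}(Q,Q)&=-K\sinh s\cosh s\,|c|^2.
\end{align*}
So \(-s\) is plurisubharmonic, and \(\Psi:=-s+\re f\) has Levi form \(-K_0\sinh s\cosh s\,|c|^2\). Also \(|Qs|^2=|a|^2\). The function \(t\mapsto-\log(1-e^{2t})\) is increasing and strictly convex for \(t<0\). Therefore
\[\psi:=e^{2\Psi}-\log(1-e^{-2s})=|\mu|^2e^{2\re f}-\log(1-|\mu|^2)\]
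is strictly plurisubharmonic on \(Z\setminus M\). The last expression shows that \(\psi\) is an admissible exhaustion.
\end{proof}

\section{Stein Subsets and Invariant Distributions}

\begin{proof}[Proof of Theorem~\ref{stein}] Let \(\psi\) be admissible and choose \(x_0\notin U\). The line bundle \(\cO(Z_{x_0})\) has a section \(e\) whose divisor is \(Z_{x_0}\), and it has degree one on \(M\). We may thus give it a Hermitian metric whose curvature form \(\omega_0\) is positive on \(TM\). Then \(\omega_0\) is positive on the null vectors of \(i\partial\db\psi\). By compactness, on each sublevel set of \(\psi\) the form \(\omega_0+Ci\partial\db\psi\) is positive for all large \(C\). Hence, for a convex function \(\tau\) which increases fast enough,
\begin{equation}\label{eq:kahler}
\omega_0+i\partial\db(\tau\circ\psi)>0\quad\mbox{on }Z,
\end{equation}
and \(-\log|e|^2+\tau\circ\psi\) is a strictly plurisubharmonic exhaustion of \(Z\setminus Z_{x_0}\). So \(Z\setminus Z_{x_0}\) is Stein.

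If \(D\subset Z\) is a coordinate ball, then
\[D\cap\pi^{-1}(U)=\bigcap_{x\notin U}(D\setminus Z_x).\]
Each \(D\setminus Z_x\) is pseudoconvex, being the complement of a complex curve in a ball. An open set which is an intersection of pseudoconvex open sets is pseudoconvex. Thus \(\pi^{-1}(U)\) is a locally Stein open subset of a Stein manifold, and it is Stein by the theorem of Docquier and Grauert \cite{DG}.
\end{proof}

To control growth we use a holomorphic volume form. The structure equations \(d\alpha=\beta\wedge\nu\) and \(d\beta=\nu\wedge\alpha\) give
\begin{equation}\label{eq:Theta}
\begin{split}
\Theta&:=(\cosh s\,\beta+i\sinh s\,\alpha)\wedge\left(\nu+i\,ds-\frac{\lambda\alpha}{\cosh s}\right)\\
&\phantom{:}=d\vartheta+\lambda\,\alpha\wedge\beta,\qquad\mbox{where }\ \vartheta:=\cosh s\,\alpha-i\sinh s\,\beta.
\end{split}
\end{equation}
Both factors in the first line annihilate \(A\) and \(B\). The form \(\lambda\alpha\wedge\beta\) is pulled back from \(M\), so \(\Theta\) is closed. Hence \(\Theta\) is a holomorphic \(2\)-form on \(Z\setminus M\). As a density,
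\begin{equation}\label{eq:vol}
\Theta\wedge\bar\Theta=2\sinh(2s)\,d\Sigma^3\,ds.
\end{equation}
Near \(M\) this is comparable to \(|\mu|^{-4}\) times a smooth volume form. So \(\Theta\) has no zeros, and it has a pole of order exactly two along \(M\).

\begin{proof}[Proof of Theorem~\ref{main}(2)] We use the following form of the \(L^2\) estimate for \(\db\) \cite{D}. Consider a K\"ahler surface with a smooth plurisubharmonic exhaustion, and a smooth plurisubharmonic function \(\phi\) on it. Let \(\gamma\) be a smooth \(\db\)-closed \((2,1)\)-form, compactly supported in the set where \(\phi\) is strictly plurisubharmonic. Then \(\gamma=\db\xi\) for a smooth \((2,0)\)-form \(\xi\) with
\[\int e^{-\phi}\,\xi\wedge\bar\xi\leq C\int|\gamma|^2e^{-\phi}\,dV.\]
Here \(C\) is absolute. The norm and volume on the right are those of \(i\partial\db\phi\), and \(|\gamma|^2dV\) decreases when this form increases. By (\ref{eq:kahler}), \(Z\) is K\"ahler, so the estimate applies.

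Let \(f\in\cO(Z)\), take \(\psi\) from Proposition~\ref{admissible}, and fix \(b>\max_M\psi\). Choose a cutoff \(\chi\) equal to \(1\) on \(\{\psi\leq b+1\}\) and supported in \(\{\psi\leq b+2\}\). Choose a smooth convex \(\tau\) which vanishes exactly on \((-\infty,b]\) and has \(\tau'=1\) near \(+\infty\). Apply the estimate with
\[\gamma:=\db\chi\wedge f\Theta,\qquad \phi_m:=\psi+m\,\tau\circ\psi,\quad m\in\mathbb N.\]
Writing the solution as \(h_m\Theta\), we get
\[\int|h_m|^2e^{-\phi_m}\,\Theta\wedge\bar\Theta\leq C'e^{-m\tau(b+1)},\]
with \(C'\) independent of \(m\). The function \(h_m\) is bounded near \(M\), so \(f_m:=\chi f-h_m\) is holomorphic on all of \(Z\). On \(\{\psi<b\}\) the weight does not depend on \(m\). Hence \(f_m\to f\) locally uniformly on this set.

For small \(s\), the weight \(e^{-\phi_m}\) is comparable to \(s^{m+1}\). If \(f_m=\sum e^{-ks}w_k\), then (\ref{eq:vol}) gives
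\[\sum_k\|w_k\|_{L^2}^2\int_0^1e^{-2ks}s^{m+2}\,ds<\infty.\]
The integral is comparable to \((1+k)^{-m-3}\), so \(f_m\) is temperate. Since \(b\) can be arbitrarily large, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(3)] The ring \(\cO_{Y,y_0}\) consists of the germs of holomorphic functions along \(M\). Let \(\mathfrak a_m\) be the ideal of those which vanish to order at least \(m\) on \(M\), so that \(\mathfrak a_1=\mathfrak m\). Let \(\mathfrak b\) be the ideal generated by \(f^1,\dots,f^n\).

If \(f\in\mathfrak a_m\), then its leading coefficient \(w_m\) lies in \(\mathcal H_m\) by (\ref{eq:rec}). By Max Noether's theorem \cite{FK}, \(\mathcal H_m\) consists of the homogeneous polynomials of degree \(m\) in \(a^1,\dots,a^n\). Subtracting from \(f\) the corresponding polynomial in \(f^1,\dots,f^n\) leaves an element of \(\mathfrak a_{m+1}\). Hence
\[\mathfrak a_m/\mathfrak a_{m+1}\cong\mathcal H_m,\qquad \mathfrak a_m=\mathfrak b^m+\mathfrak a_l\quad\mbox{for all }l\geq m.\]

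Near \(M\) the functions \(f^j\) generate the ideal sheaf of \(M\). Therefore \(\mathfrak a_l\) is the stalk at \(y_0\) of \(R_*(\mathfrak m^l\cO_Z)\). Grauert's comparison theorem \cite{Gr2} says that, for any given \(k\), this stalk is contained in \(\mathfrak m^k\) once \(l\) is large. Taking \(m=1\) and \(k=2\) gives \(\mathfrak m=\mathfrak b+\mathfrak m^2\), so \(\mathfrak m=\mathfrak b\) by Nakayama's lemma. Taking \(k=m\) then gives \(\mathfrak a_m=\mathfrak m^m\).
\end{proof}

\section{Conjugate Points}

It is shown in \cite{BLP} that fibrewise holomorphic invariant distributions are smooth along geodesics with conjugate points. We have to deal with functions of arbitrary growth, so we argue differently. A conjugate pair makes \(Z\) resemble a wedge in \(\C^2\) of opening greater than \(\pi\). In such a wedge one can slide discs towards the edge, as in the classical local tube theorem. Our coordinates are only approximately holomorphic, so we replace the discs by thin tubes with pseudoconcave boundary.

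\begin{proof}[Proof of Theorem~\ref{conj}] We shall find a compact set \(\cK\subset Z\), and points \(z_c\) which leave every compact set as \(c\to0\), such that
\begin{equation}\label{eq:hull}
f(z_c)\leq\max\nolimits_\cK f
\end{equation}
for every smooth plurisubharmonic \(f\) on \(Z\). This rules out an exhaustion. Applied to the squared modulus of a holomorphic function, it also shows that the hull of \(\cK\) is not compact.

\textit{Step 1: coordinates.} Suppose that a solution of \(\ddot y+\K y=0\) along \(\varphi_t(v)\) vanishes at \(t_1<t_2\) and is positive in between. Parametrize a small disc through \(v\), transverse to the flow, by \(p=(p_1,p_2)\in\R^2\), with \(p=0\) at \(v\). The map \((p,t)\mapsto\varphi_t(p)\) is a local diffeomorphism near \(\{0\}\times[t_1,t_2]\), and we pull everything back by it. Then \(Fp=0\), and the vectors \(Vp,X_\bot p\in\R^2\) are independent. Moreover
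\[FVp=X_\bot p,\qquad FX_\bot p=[F,X_\bot]p=-\K Vp.\]
So the components of \(Vp\) form a basis of solutions of the Jacobi equation, and \(\arg Vp\) has non-zero \(t\)-derivative. After a linear change of \(p\), the given solution is \(Vp_2\). Then \(\arg Vp\) sweeps out \([0,\pi]\) along \(\{0\}\times[t_1,t_2]\).

Define the \(\C^2\)-valued function
\[\zeta:=\sum_{j=0}^7\frac{(is)^j}{j!}V^jp.\]
Then \(A\zeta=O(s^7)\). Since \([A,B]=0\), we also have \(A(B\zeta)=O(s^7)\), while \(B\zeta=0\) at \(s=0\). Comparing Taylor coefficients in \(s\) gives \(B\zeta=O(s^8)\).

We have \(\re\zeta=p+O(s^2)\) and \(\im\zeta=s(Vp+O(s^2))\). The map
\[(p,t,s)\mapsto(\re\zeta,\ \arg\im\zeta,\ |\im\zeta|)\]
is therefore smooth up to \(s=0\), and it is a diffeomorphism near \(\{0\}\times[t_1,t_2]\times\{0\}\). For some \(\varepsilon_0>0\), its inverse yields a local diffeomorphism \(\iota:W\to Z\) from the wedge
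\[W:=\{\zeta\in\C^2:|\re\zeta|<\varepsilon_0,\ 0<|\im\zeta|<\varepsilon_0,\ -\varepsilon_0<\arg\im\zeta<\pi+\varepsilon_0\}.\]
On \(W\), \(s\) is comparable to \(|\im\zeta|\).

Let \(J\) be the complex structure pulled back by \(\iota\), and let \(J_0\) be the standard one. At \(s=0\) the vectors \(A\bar\zeta=2Vp\) and \(s^{-1}B\bar\zeta=-2iX_\bot p\) are independent, whereas \(A\zeta\) and \(s^{-1}B\zeta\) are \(O(s^7)\). Hence \(J-J_0\) is \(s^7\) times a smooth function of \((p,t,s)\). A derivative in \(\zeta\) costs at most one power of \(s\), so
\[|J-J_0|\leq Cs^7,\qquad|\nabla J|\leq Cs^6.\]
For a real vector \(\xi\), write the Levi form as \(\mathcal L_Jf(\xi):=-d(df\circ J)(\xi,J\xi)\). Then
\begin{equation}\label{eq:err}
|\mathcal L_Jf(\xi)-\mathcal L_{J_0}f(\xi)|\leq C\left(s^7|\nabla^2f|+s^6|\nabla f|\right)|\xi|^2.
\end{equation}

\textit{Step 2: tubes.} Let \(\varepsilon>0\) be small and \(0<c\leq\varepsilon^2\). The constants below depend on neither. Put
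\[h:=\zeta_2-i(c+\zeta_1^2),\qquad d:=(c^2+|\zeta_1|^2)^{1/2},\qquad\rho:=\log|h|^2-6\log d-|\zeta_1|^2,\]
and \(T_c:=\{|\zeta_1|\leq\varepsilon,\ \rho\leq0\}\). This set is compact and contains \((0,ic)\).

We check that \(T_c\subset W\). Let \(q:=c+|\zeta_1|^2\) and \(y:=\im\zeta_1\). On \(T_c\) we have \(|h|\leq2d^3\leq q/4\), and
\[\im\zeta_2=q-2y^2+\im h.\]
If \(y^2\leq q/4\), then \(\im\zeta_2\geq q/4\). Otherwise \(|y|\geq q/4\) and \(\im\zeta_2\geq-2\varepsilon|y|\). In both cases
\[q/4\leq|\im\zeta|\leq Cd,\qquad-2\varepsilon\leq\arg\im\zeta\leq\pi+2\varepsilon.\]
Also \(|\re\zeta|\leq C\varepsilon\). So \(T_c\subset W\), and \(s\leq Cd\) on \(T_c\). Furthermore, for fixed \(\varepsilon\) the faces \(T_c\cap\{|\zeta_1|=\varepsilon\}\) all lie in one compact subset of \(W\). Let \(\cK\) be its image under \(\iota\), and set \(z_c:=\iota(0,ic)\). Then \(s(z_c)\to0\) as \(c\to0\).

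On the part of \(T_c\) where \(\rho=0\), \(|h|\) is comparable to \(d^3\). There \(d\rho\neq0\), \(|\nabla\rho|\leq Cd^{-3}\) and \(|\nabla^2\rho|\leq Cd^{-6}\). For \(J_0\), the function \(\log|h|^2\) is pluriharmonic and \(\log d\) is plurisubharmonic. So (\ref{eq:err}) gives
\[\mathcal L_J\rho(\xi)\leq-4|\xi_1|^2+Cd|\xi|^2.\]
Now suppose that \(\xi\neq0\) and \(d\rho(\xi)=d\rho(J\xi)=0\). Then \(|d\rho(J_0\xi)|\leq Cd^4|\xi|\), that is,
\[\left|\frac{\xi_2-2i\zeta_1\xi_1}{h}-\left(\frac{3\bar\zeta_1}{d^2}+\bar\zeta_1\right)\xi_1\right|\leq Cd^4|\xi|.\]
Multiplying by \(|h|\) gives \(|\xi_2|\leq Cd|\xi|\). For small \(\varepsilon\) we conclude that \(\mathcal L_J\rho(\xi)<0\).

\textit{Step 3: the maximum principle.} Let \(f\) be smooth and plurisubharmonic on \(Z\), and let \(\delta>0\). By (\ref{eq:err}), \(f_\delta:=f\circ\iota+\delta|\zeta|^2\) is strictly plurisubharmonic for \(J\) on \(T_c\). So it has no interior maximum. Suppose that its maximum on \(T_c\) is attained at a point where \(\rho=0\) and \(|\zeta_1|<\varepsilon\). At this point \(df_\delta=\kappa\,d\rho\) with \(\kappa\geq0\), and the Hessian of \(f_\delta-\kappa\rho\) is non-positive on \(\ker d\rho\). For \(\xi\) as in Step 2 we get
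\[0<\mathcal L_Jf_\delta(\xi)\leq\kappa\,\mathcal L_J\rho(\xi)\leq0,\]
a contradiction. The maximum is thus attained where \(|\zeta_1|=\varepsilon\), and letting \(\delta\to0\) proves (\ref{eq:hull}).
\end{proof}

\section{Rigidity of Biholomorphisms}

In this section \(\lambda=0\), the surfaces are closed and Anosov, and \(\psi_0\) is built from the function \(u\) of Lemma~\ref{super}. We begin with a bounded exhaustion which vanishes linearly at the boundary.

\begin{lemma}\label{bounded} There is a continuous, bounded, negative plurisubharmonic function \(G\) on \(Z\) such that \(-G\) is comparable to \(\min(s,1)\).
\end{lemma}
\begin{proof} Let \(\tau(t):=-e^{-t}+e^{-3t/2}\). For large \(t\) we have \(\tau'>0\) and
\[\tau''/\tau'=-1+\tfrac34e^{-t/2}+O(e^{-t}).\]
Since \(e^{-\psi_0}=se^u\), Proposition~\ref{levi} gives
\[\frac{L_{\tau\circ\psi_0}(Q,Q)}{\tau'\circ\psi_0}=E|b|^2+\tfrac34\sqrt{se^u}\,|a-ibFu|^2+O(s)(|a|^2+|b|^2).\]
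The first two terms together are at least a positive constant times \(\sqrt s\,(|a|^2+|b|^2)\). So \(\tau\circ\psi_0\) is plurisubharmonic for small \(s\), and we may take \(G:=\tau(\max(\psi_0,t_1))\) with \(t_1\) large.
\end{proof}

The first and last steps of the next proof are adaptations of two standard arguments about holomorphic maps, the Hopf lemma and H.~Cartan's uniqueness theorem.

\begin{proof}[Proof of Theorem~\ref{rigid}] Let \(\Phi:Z_1\to Z_2\) be a biholomorphism. By Lemma~\ref{curves} it maps \(M_1\) to \(M_2\), and we use its restriction to identify both with one Riemann surface \(M\). Then \(g_1\) and \(g_2\) are conformal, and \(\pi\circ\Phi\) is homotopic to \(\pi\). Subscripts will indicate the metric to which an object belongs.

\textit{Step 1: \(s\circ\Phi\) is comparable to \(s\) for small \(s\).} The function \(G_2\circ\Phi\) is negative and subharmonic on each fibre of \(Z_1\). It is at most some \(-c<0\) on the compact set \(\{s=1\}\). The maximum principle on annuli gives \(G_2\circ\Phi\leq-cs\) for \(s\leq1\), and so \(s\leq C\,s\circ\Phi\) by Lemma~\ref{bounded}. The same argument for \(\Phi^{-1}\), together with properness, gives the reverse inequality.

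\textit{Step 2: \(\Phi^*\Theta_2=\kappa\Theta_1\) for a constant \(\kappa\neq0\).} Both forms have double poles along \(M\) and no zeros. So \(f:=\Phi^*\Theta_2/\Theta_1\) is holomorphic and nowhere zero on \(Z_1\). Write \(f=\sum e^{-ks}w_k\). By (\ref{eq:vol}) and Step 1, for small \(\delta\),
\[\delta^2\sum_ke^{-2k\delta}\|w_k\|^2_{L^2}\leq\int_{s<\delta}|f|^2\,\Theta_1\wedge\bar\Theta_1\leq\int_{s<C\delta}\Theta_2\wedge\bar\Theta_2\leq C'\delta^2.\]
Hence \(\sum w_k\) is an invariant function in \(L^2(SM_1)\). It is constant, since the flow is ergodic.

By (\ref{eq:Theta}), the \(1\)-form \(\varsigma:=\Phi^*\vartheta_2-\kappa\vartheta_1\) is closed on \(Z_1\setminus M\). The fibre of \(SM_1\) is torsion in homology. So the integral of \(\varsigma\) over a loop depends only on the homology class of its projection \(\gamma\) to \(M\), and we denote it by \(\varsigma(\gamma)\).

\textit{Step 3: the lengths of closed geodesics.} Let \(\gamma\) be a closed \(g_1\)-geodesic with initial vector \(v\) and length \(\ell_1\). Let \(\ell_2\) be the length of the unique closed \(g_2\)-geodesic freely homotopic to it. We claim that
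\begin{equation}\label{eq:len}
\pm\ell_2=\kappa\ell_1+\varsigma(\gamma)
\end{equation}
for some choice of sign.

By Proposition~\ref{levi}, for small \(s\) the forms \(\omega_j:=i\partial\db\psi_{0,j}\) are K\"ahler. The associated metrics are uniformly equivalent to
\begin{equation}\label{eq:metric}
\alpha^2+s^{-2}(\beta^2+\nu^2+ds^2).
\end{equation}
By Step 1, \(\Phi^*\omega_2=\omega_1+i\partial\db\phi\), where \(\phi:=\psi_{0,2}\circ\Phi-\psi_{0,1}\) is bounded for small \(s\).

For small \(y\in\R^2\), let \(j(t,y)\) be obtained from \(\varphi_t(v)\) by flowing for time \(y_2\) along \(V\), and then for time \(y_1\) along \(X_\bot\). For small \(\delta>0\) consider the immersion
\[j_\delta(t,y,r):=(j(t,\delta y),\delta r)\]
of \(N:=(\R/\ell_1\mathbb Z)\times\{|y|\leq1\}\times[1,2]\) into \(Z_1\setminus M\). At \(y=0\), the differential of \(j\) sends \(\partial_t,\partial_{y_1},\partial_{y_2}\) to \(X,X_\bot,V\). It follows that the pullbacks by \(j_\delta\) of \(X,sX_\bot,sV,s\partial_s\) extend smoothly to \(\delta=0\), and remain a frame there. By (\ref{eq:AB}), the pulled back complex structures are therefore bounded in \(C^1(N)\). The pullbacks of (\ref{eq:metric}) are uniformly equivalent to the flat metric of \(N\).

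Fix a non-negative cutoff \(\chi\), not identically zero and supported in the interior of \(N\), which does not depend on \(t\). We omit \(j_\delta^*\) from the notation. Integration by parts gives
\[\int_N\chi\,\Phi^*\omega_2\wedge\omega_1=\int_N\chi\,\omega_1^2+\int_N\phi\,i\partial\db\chi\wedge\omega_1\leq C,\]
with \(C\) independent of \(\delta\). The left side is comparable to \(\int_N\chi|d(\Phi\circ j_\delta)|^2\), where the target carries the metric (\ref{eq:metric}). By Fubini's theorem we can choose \((y,r)\), depending on \(\delta\), so that the image under \(\Phi\) of the loop \(c_\delta:=j_\delta(\cdot,y,r)\) has bounded energy.

Write \(\Phi\circ c_\delta=(v_\delta,s_\delta)\). By Step 1, \(s_\delta\leq C\delta\). Hence the loops \(v_\delta\) are bounded in \(H^1\), and \(\beta(\dot v_\delta)\) and \(\nu(\dot v_\delta)\) tend to zero in \(L^2\). Along a subsequence they converge, uniformly and weakly in \(H^1\), to a loop \(v_0\) which is tangent to \(X\). This loop moves along a single orbit, and it closes up after the net time \(T:=\int_{v_0}\alpha\). Its projection is freely homotopic to \(\gamma\), so \(|T|=\ell_2\). Finally,
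\[\int_{\Phi\circ c_\delta}\vartheta_2=\kappa\int_{c_\delta}\vartheta_1+\varsigma(\gamma).\]
The left side tends to \(T\), and \(\int_{c_\delta}\vartheta_1\) tends to \(\ell_1\). This proves (\ref{eq:len}).

Now apply (\ref{eq:len}) to the reversed geodesic and add the two equations. As \(\kappa\neq0\), the two signs must agree, and we get \(\pm\ell_2=\kappa\ell_1\). So \(\kappa\) is real, and \(g_2\) and \(\kappa^2g_1\) have the same marked length spectrum. Conformal Anosov metrics with the same marked length spectrum are equal, by Katok's argument \cite{K} (see also \cite{GLP}). Hence \(g_2=\kappa^2g_1\).

\textit{Step 4: automorphisms.} After composing with the lift of this homothety, we may assume that \(\Phi\) is an automorphism of \(Z=Z_1\) which fixes \(M\) pointwise. By Step 3, \(\Phi^*\Theta=\kappa\Theta\) with \(\kappa=\pm1\). On the normal bundle of \(M\), \(\Phi\) acts by a holomorphic function, which is a constant. Comparing the double poles shows that this constant is \(\kappa^{-1}\). Composing with the antipodal map if necessary, we may assume that it is \(1\). We must show that \(\Phi\) is the identity.

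We first claim that the iterates \(\Phi^k\) map \(\cK:=\{s\geq1\}\cup M\) into a fixed compact set. Otherwise \(\max_\cK G\circ\Phi^k\to0\) along a subsequence. The functions \(G\circ\Phi^k\) are plurisubharmonic and uniformly bounded, so a further subsequence converges in \(L^1_{\mathrm{loc}}\). By Hartogs' lemma and the maximum principle, the limit is zero. Thus, for any \(\delta>0\), some iterate maps at least half of the volume of \(\{1\leq s\leq2\}\) into \(\{s<\delta\}\). This is impossible for small \(\delta\), since \(\Phi\) preserves the volume (\ref{eq:vol}). The claim follows.

Let \(f\in\cO(Z)\), and suppose that \(h:=f\circ\Phi-f\) is not zero. Let \(h_m\neq0\) be its leading coefficient along \(M\). Since \(\Phi\) acts trivially on \(M\) and on its normal bundle, each \(h\circ\Phi^l\) has the same leading coefficient. Hence
\[f\circ\Phi^k-f=\sum_{l=0}^{k-1}h\circ\Phi^l\]
has leading coefficient \(kh_m\). But the left side is bounded on \(\cK\) independently of \(k\), which contradicts the Cauchy estimates on the fibres. So \(f\circ\Phi=f\) for every \(f\in\cO(Z)\). By Theorem~\ref{main}, holomorphic functions separate the points of \(Z\setminus M\). Thus \(\Phi\) is the identity.

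\textit{Step 5: the algebras.} By Theorem~\ref{main}, \(\cO(Z_j)=\cO(Y_j)\) with \(Y_j\) Stein. Finite dimensional Stein spaces with isomorphic \(\C\)-algebras of holomorphic functions are biholomorphic \cite{F}. The resolution \(Z_j\to Y_j\) contracts no rational curve, so it is the minimal resolution, which is unique. An isomorphism of the algebras therefore yields a biholomorphism \(Z_1\to Z_2\), and the previous steps apply.
\end{proof}

\end{document}
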